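\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\ii{{\rm i}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Eddy viscosity and its Gaussian fluctuations for the unforced 2D Euler equations with a random gas of vortex pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-40pt}

\begin{abstract}
We consider the deterministic Euler equations on the plane, without forcing, viscosity or noise. The initial vorticity is the sum of an arbitrary bounded, compactly supported function and a dilute Poisson gas of small, fast vortex pairs whose law does not depend on that function. We prove that the velocity converges, at the optimal rate, to the solution of the Navier--Stokes equations with an explicit eddy viscosity. The fluctuations are Gaussian and are driven by a transport noise with explicit covariance. Thus both the eddy viscosity and the noise are produced by the Euler dynamics itself.
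\end{abstract}

\section{Introduction}

The eddy viscosity hypothesis of Boussinesq says that small-scale motion acts on the large scales of a fluid as a viscosity. Its best developed mathematical form starts from a stochastic model. After the work of Galeati \cite{Gal} on linear transport, Flandoli, Galeati and Luo \cite{FGL} obtained the 2D Navier--Stokes equations as a scaling limit of the Euler equations with transport noise, and Luo \cite{Luo} obtained the viscous Boussinesq system from the inviscid one. The theory now includes convergence rates \cite{FGLrate}, Gaussian fluctuations \cite{GL}, jump noise \cite{LuoTeng} and rough noise \cite{LuoTang}.

In all these results the noise is postulated. It is motivated in \cite[Section 1.2]{Luo} by splitting the vorticity of a deterministic ideal fluid into a resolved part and a small-scale part, and replacing the velocity of the latter by a white noise. This replacement has been justified when the small scales receive their own strong damping and additive white noise \cite{FP, DP}, and when they are a prescribed random field \cite{DH, DHM}. In both cases the loss of memory is supplied from outside. The underlying question is whether the Euler equations alone can produce an eddy viscosity. Flexibility results such as \cite{SW} do not answer it, because there the small scales are designed from the desired limit, whereas a viscosity law must hold for all resolved data with the same small scales. We prove such a law for one class of small scales, keeping the full interaction between the two parts.

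\subsection{Deterministic 2D Euler and Navier--Stokes equations}

Let $K(x)=x^\perp/(2\pi|x|^2)$ be the Biot--Savart kernel on $\R^2$, where $x^\perp=(-x_2,x_1)$. The Euler equations read
\begin{equation}\label{Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega .
\end{equation}
We recall some classical facts, see \cite{Yud, MPbook}. Put $\ell(r)=r\log({\rm e}+1/r)$, an increasing concave function. Then
\begin{equation}\label{BS}
\|K*f\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2},\qquad |K*f(x)-K*f(y)|\le C\|f\|_{L^1\cap L^\infty}\,\ell(|x-y|).
\end{equation}
For data in $L^1\cap L^\infty$, \eqref{Euler} has a unique weak solution in $L^\infty(0,T;L^1\cap L^\infty)$, and it is transported by the measure preserving flow $Y_t$ of $u$. If $f_n$ is bounded in $L^1\cap L^\infty$ and $f_n\rightharpoonup f$ weakly in $L^2$, then $K*f_n\to K*f$ locally uniformly. By compactness and uniqueness, the Euler solutions with data $f_n$ then converge weakly, at each time, to the solution with datum $f$.

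Our resolved data belong to
$$\K_M=\{\omega_0:\ |\omega_0|\le M\mathbf 1_{B_M}\},$$
where $B_M$ is the disc of radius $M$ about the origin. For $\nu>0$ and $\omega_0\in\K_M$, the Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t\bar\omega+\bar u\cdot\nabla\bar\omega=\nu\Delta\bar\omega,\qquad \bar u=K*\bar\omega,\qquad \bar\omega_0=\omega_0
\end{equation}
also have a unique solution in $L^\infty(0,T;L^1\cap L^\infty)$, see e.g.\ \cite{BA}. Its integral is conserved, its $L^p$ norms do not increase, and $\int|x|^2|\bar\omega_t|\,\d x$ is bounded on $[0,T]$ uniformly over $\K_M$. If $\omega_0\in C_c^\infty$, all derivatives of $\bar\omega$ are bounded in $L^1\cap L^\infty$ on $[0,T]$.

\subsection{Our model and main results}

Two point vortices of circulations $\pm\Gamma$ at distance $2a$ translate with speed $V=\Gamma/(4\pi a)$. We label such a pair by a \emph{mark} $z=(\tau,e,h)$, where $e\in S^1$ is its direction and $\tau,h$ are determined by its free path
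$$\bar Z(t)=V(t-\tau)e+he^\perp .$$
Fix a radial probability density $\varrho\in C_c^\infty(B_1)$ and put $\varrho_\eps=\eps^{-2}\varrho(\cdot/\eps)$. The smooth pair with mark $z$ has initial vorticity
$$\omega^z=\Gamma\big[\varrho_\eps(\,\cdot-\bar Z(0)-ae^\perp)-\varrho_\eps(\,\cdot-\bar Z(0)+ae^\perp)\big],\qquad \Gamma=4\pi aV .$$
Throughout, the core radius $\eps=\eps(V)$ is any positive function with $\eps(V)\le\eps_*(V)$. The threshold $\eps_*$ depends only on $\varrho$ and is defined in \eqref{epsstar}.

Fix $\beta,T>0$ and let $\d e$ be the uniform probability measure on $S^1$. For $a\in(0,1)$, let $\Pi$ be a Poisson process of marks with intensity
\begin{equation}\label{intensity}
\beta a^{-3}\,\d\tau\,\d e\,\d h\qquad\text{on }(0,T)\times S^1\times[-1/a,1/a].
\end{equation}
Since $\d\tau\,\d h=V^{-1}\d\bar Z(0)$, this is a homogeneous isotropic gas of number density $\beta a^{-3}/V$, of which we keep the pairs aimed to cross $B_{1/a}$ during $(0,T)$. We study the solution of \eqref{Euler} with initial vorticity
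\begin{equation}\label{data}
\omega|_{t=0}=\omega_0+\sum_{z\in\Pi}\omega^z .
\end{equation}
As in \cite[Section 1.2]{Luo}, it splits as $\omega=\omega_R+\omega_S$, where $\omega_R$ starts from $\omega_0$, $\omega_S$ starts from the gas, and both are transported by $u=K*(\omega_R+\omega_S)$. The only randomness is in the initial condition.

A passing pair moves a fluid particle with impact parameter $ab$ forward by a distance $a\xi(b)$, known as the Darwin drift \cite{Dar}. The function $\xi>0$ has no parameters and is constructed in Lemma \ref{lem-drift}. We set
\begin{equation}\label{nu}
m_p=\int_\R\xi(b)^p\,\d b\in(0,\infty)\quad(p=1,2,3),\qquad \nu=\frac{\beta m_2}{4}.
\end{equation}
From now on $(\bar\omega,\bar u)$ is the solution of \eqref{NS} with this viscosity.

\begin{theorem}[Eddy viscosity]\label{thm-LLN}
For every $M>0$ there is $C=C(\beta,T,M)$ such that, for all $a\in(0,1)$ and $t\in[0,T]$, the velocity of the Euler solution with datum \eqref{data} satisfies
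$$\limsup_{V\to\infty}\ \sup_{\omega_0\in\K_M}\E\Big[1\wedge\|u_t-\bar u_t\|_{L^2(B_{1/a})}^2\Big]\le Ca .$$
\end{theorem}

Here $u$ is the full velocity, with no averaging or filtering. If $\omega_0$ is smooth, then $u$ is a classical solution of the Euler equations. Every $\nu>0$ is obtained by a choice of $\beta$.

The next order is governed by a transport noise. Let $W$ be the divergence free Gaussian field, Brownian in time, with spatial covariance
\begin{equation}\label{Q}
Q(x)=\frac{\beta m_1^2}{\pi}\,\frac{x\otimes x}{|x|^3}.
\end{equation}
Let $\zeta$ be the Gaussian solution, made precise in \eqref{zeta}, of
\begin{equation}\label{fluct}
\d\zeta+\big(\bar u\cdot\nabla\zeta+(K*\zeta)\cdot\nabla\bar\omega\big)\d t+\d W\cdot\nabla\bar\omega=\nu\Delta\zeta\,\d t,\qquad\zeta_0=0 .
\end{equation}

\begin{theorem}[Fluctuations]\label{thm-CLT}
Let $\omega_0\in C_c^\infty(\R^2)$, $t_1,\dots,t_m\in[0,T]$ and $\phi^1,\dots,\phi^m\in C_c^\infty(\R^2)$. As $V\to\infty$ and then $a\to0$,
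$$\big(a^{-1/2}\<\omega_{t_j}-\bar\omega_{t_j},\phi^j\>\big)_{j\le m}\longrightarrow\big(\<\zeta_{t_j},\phi^j\>\big)_{j\le m}\quad\text{in law}.$$
\end{theorem}

In particular, the rate in Theorem \ref{thm-LLN} cannot be improved. A passive temperature acquires the same coefficient $\nu$, as it does in the stochastic model of \cite{Luo}.

\begin{corollary}[Eddy diffusivity]\label{cor-scalar}
Let $\omega_0,\phi\in C_c^\infty(\R^2)$ and $\theta_0\in\K_M$. Let $\theta_t=\theta_0\circ Y_t^{-1}$, and let $\bar\theta$ solve $\partial_t\bar\theta+\bar u\cdot\nabla\bar\theta=\nu\Delta\bar\theta$ with datum $\theta_0$. Then, for $t\in[0,T]$ and with $C$ independent of $a$,
$$\limsup_{V\to\infty}\E|\<\theta_t-\bar\theta_t,\phi\>|^2\le Ca .$$
\end{corollary}

\begin{remark}
The scope of these results is limited in three ways.
\begin{itemize}
\item[(i)] The plane is essential. The pairs start far away, cross the resolved flow once, and do not collide with each other. We do not treat the torus, or a gas with collisions.
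\item[(ii)] The limit is iterated, and the cores are extremely small. The energy of the gas diverges, as does that of a white-in-time velocity.
\item[(iii)] The temperature is passive. We do not treat the buoyancy force of \cite{Luo}: with thermal diffusion it creates vorticity at the cores, which our confinement lemma does not control.
\end{itemize}
\end{remark}

The formula for $\nu$ is due to Thiffeault and Childress \cite{TC}, who derived it on physical grounds for a passive tracer stirred by non-interacting bodies on prescribed straight paths. Here the stirrers are part of the fluid and are deflected by the vorticity they mix. The main difficulty is that a pair travels a distance of order $V$ and must still hit its target, while earlier pairs drag resolved vorticity arbitrarily far. We show that this vorticity stays near the outgoing rays, which the incoming pairs avoid. The confinement of the cores follows the methods of \cite{MP, ISG}. The use of a mild formulation for the rate is borrowed from \cite{FGLrate}, and the closest analogues of Theorem \ref{thm-CLT} are in \cite{GL, DH}.

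Section 2 shows that each fast pair acts on the fluid as an instantaneous shear. Theorem \ref{thm-LLN} is proved in Section 3, and Theorem \ref{thm-CLT} and Corollary \ref{cor-scalar} in Section 4. The confinement lemma is proved in the appendix.

\section{Euler flow crossed by finitely many vortex pairs}

We begin with one pair of point vortices with $a=V=1$. Identify $\R^2$ with $\mathbb C$. The pair located at $\pm\ii$ moves along the real axis and generates the field
$$U(y)=4\pi\big[K(y-\ii)-K(y+\ii)\big]=\frac4{\bar y^2+1}.$$

\begin{lemma}\label{lem-drift}
For $c\in\R$ and $b\ne0$, the equation $\dot q(s)=U(q(s)-s)$ has a unique solution near $s=-\infty$ with $q(-\infty)=c+\ii b$. It extends to all $s\in\R$, stays at positive distance from $s\pm\ii$, and $q(+\infty)=c+\xi(b)+\ii b$. The function $\xi$ is even, positive and continuous on $\R\setminus\{0\}$, and
$$\xi(b)\le C\log(2+1/|b|)\quad(|b|\le3),\qquad \xi(b)\le C|b|^{-3}\quad(|b|\ge3).$$
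\end{lemma}

\begin{proof}
By symmetry, take $b>0$. The point $y=q-s$ solves
$$\dot y=U(y)-1=\nabla^\perp H(y),\qquad H(y)=y_2+2\log\frac{|y-\ii|}{|y+\ii|},$$
and the condition at $-\infty$ forces $H(y)\equiv b$. The only critical points of $H$ are the nondegenerate saddles $\pm\sqrt3$. They lie on the real axis, where $H=0$. Hence $\{H=b\}$ is a smooth curve, bounded in $y_2$ and away from $\pm\ii$.

For $|y|\ge3$ we have $|U|\le1/2$, so $\partial_2H\in[1/2,3/2]$. Thus $\{H=b\}$ is a graph over $\{|y_1|\ge3\}$, asymptotic to $y_2=b$. It therefore has exactly one unbounded component $\gamma_b$, which is an orbit running from $y_1=+\infty$ to $y_1=-\infty$ in the upper half plane. Along it $|U(y(s))|=O(s^{-2})$, so $q(\pm\infty)$ exist, and the time parametrization is fixed by $c$. This proves existence and uniqueness, with $\xi(b)=\int U_1(y(s))\,\d s$. Continuity of $\xi$ follows from continuous dependence.

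Since $H<0$ on the segment $(0,\ii)$, the curve $\gamma_b$ avoids $[-\ii,\ii]$. Off this segment $U=\nabla\varphi$, with $\varphi$ single valued and vanishing at infinity. Integrating $\frac{\d}{\d s}\varphi(y)=|U|^2-U_1$ gives the classical formula (cf.\ \cite{EBH})
$$\xi(b)=\int_\R|U(y(s))|^2\,\d s>0 .$$
On $\gamma_b$ we have $y_2\ge b$, and $|U|\le C(1+|y|)^{-2}$ uniformly in $b$ because $H<0$ near $\ii$. If $b\ge3$, then $\dot y_1\le-1/2$ and $\xi(b)\le C\int(y_1^2+b^2)^{-2}\d y_1\le Cb^{-3}$. If $b\le3$, the part $|y_1|\ge3$ contributes $O(1)$. The time spent in $\{|y_1|\le3\}$ is the integral of $|\nabla H|^{-1}$ along that part of $\gamma_b$, which is $O(\log(2+1/b))$ by the Morse lemma at the two saddles.
\end{proof}

For $e\in S^1$ and $h\in\R$, define the shear
$$S_{e,h}(x)=x+a\,\xi\Big(\frac{x\cdot e^\perp-h}{a}\Big)e .$$
It is defined off a line and is a measure preserving bijection. Given marks $z_i=(\tau_i,e_i,h_i)$ with $0<\tau_1<\dots<\tau_N<T$, write $S_i=S_{e_i,h_i}$. The \emph{kicked solution} $w$ starts from $\omega_0$, solves \eqref{Euler} between the times $\tau_i$, and satisfies
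$$w_{\tau_i}=w_{\tau_i-}\circ S_i^{-1}.$$
Thus $w_t=\omega_0\circ\Phi_t^{-1}$, where $\Phi$ is the flow of $K*w$ with the shear $S_i$ inserted at time $\tau_i$. The shears act unitarily on $L^2$, so $w_t$ depends weakly continuously on $\omega_0\in\K_M$.

With $\eps_0$ from Lemma \ref{lem-core}, we define for $V\ge1$
\begin{equation}\label{epsstar}
\eps_*(V)=V^{-3}\wedge\eps_0(V^2,V^{-3}).
\end{equation}

\begin{proposition}\label{prop-kick}
Fix $a,T,M$ and marks as above, with $e_i\ne\pm e_j$ for $i\ne j$. Let $V_n\to\infty$ and $\omega_0^n\rightharpoonup\omega_0$ in $\K_M$. Let $\omega^n=\omega_R^n+\omega_S^n$ be the Euler solution with datum $\omega_0^n+\sum_i\omega^{z_i}$ and $V=V_n$, and let $Y^n$ be its flow. For every $t\in[0,T]\setminus\{\tau_1,\dots,\tau_N\}$:
\begin{itemize}
\item[\rm(i)] $Y^n_t\to\Phi_t$ almost everywhere, and $\omega^n_{R,t}\rightharpoonup w_t$;
\item[\rm(ii)] $\supp\omega^n_{S,t}$ leaves every compact set, and $u^n_t\to K*w_t$ locally uniformly.
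\end{itemize}
\end{proposition}

\begin{proof}
We omit $n$ when possible and take it large. Constants depend on $a,T,M$ and the marks, but not on $n$. Write $\omega_S=\Gamma\sum_i(\rho_i^+-\rho_i^-)$, where the probability densities $\rho_i^\pm$ are the transported cores. Put
$$u_R=K*\omega_R,\qquad u_i=\Gamma K*(\rho_i^+-\rho_i^-),\qquad X_i^\pm=\int x\rho_i^\pm\,\d x,$$
$$Z_i=\tfrac12(X_i^++X_i^-),\qquad D_i=\tfrac12(X_i^+-X_i^-),\qquad r_i=V|t-\tau_i|,$$
and let $\bar Z_i$ be the free path of $z_i$. By \eqref{BS}, $u_R$ is bounded and log-Lipschitz, uniformly in $n$ and $t$.

The assumptions on the marks allow us to choose $\alpha\in(0,1/4)$ such that
$$|(t-\tau_i)e_i-(t-\tau_j)e_j|\ge4\alpha T\qquad(i\ne j,\ t\in[0,T]),$$
and such that the union of outgoing cones $\mathcal C=\bigcup_j\bigcup_{r\ge0}\bar B(re_j,\alpha r)$ satisfies
\begin{equation}\label{cones}
\dist(-re_i,\mathcal C)\ge\alpha r\qquad(r\ge0,\ i\le N).
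\end{equation}
Let $[0,T_n]\subset[0,T]$ be the largest interval on which, for all $i$,
\begin{align}
&\supp\rho_i^\pm\subset\bar B(X_i^\pm,2V^{-3}),\label{B1}\\
&|D_i-ae_i^\perp|\le\alpha a/8,\label{B2}\\
&|Z_i-\bar Z_i|\le1+\alpha V(t-\tau_i)_+ .\label{B3}
\end{align}
These bounds hold with room to spare at $t=0$. We work on $[0,T_n]$ and improve each of them.

\smallskip\noindent\emph{Step 1: equations for the pairs.}
By \eqref{B3}, $|Z_i-Z_j|\ge\alpha TV$ for $i\ne j$. Each pair has zero total circulation and is supported in $B(Z_i,2a)$, so
\begin{equation}\label{far}
|u_i(x)|\le CV|x-Z_i|^{-2},\qquad|\nabla u_i(x)|\le CV|x-Z_i|^{-3}\qquad\text{if }|x-Z_i|\ge4a .
\end{equation}
The field acting on a core, apart from its own, is therefore log-Lipschitz on that core with constant $CV$. Lemma \ref{lem-core} with $A=V^2$ improves the radius in \eqref{B1} to $V^{-3}$.

Since $K$ is odd, a core does not move its own centre. For the same reason, the two cores of a pair contribute the same vector to $\dot X_i^+$ and $\dot X_i^-$, namely $-\Gamma K(2D_i)+O(V^{-2})$. Moreover $|-\Gamma K(2D_i)-Ve_i|=V|D_i-ae_i^\perp|/|D_i|$. Using \eqref{far} for the other pairs, we get
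\begin{align}
|\dot Z_i-Ve_i|&\le\frac{2V}{a}|D_i-ae_i^\perp|+\frac CV+\sup_{B(Z_i,2a)}|u_R|\ \le\ \frac{\alpha V}2,\label{Zdot}\\
|\dot D_i|&\le CV^{-2}+\osc_{B(Z_i,2a)}u_R .\label{Ddot}
\end{align}

\smallskip\noindent\emph{Step 2: the resolved vorticity stays near $\mathcal C$.}
By \eqref{far} there is $A_0\ge4a$ such that $|u(x)|\le V/4$ whenever $|x-Z_j|\ge A_0$ for all $j$. Suppose a fluid trajectory $Y$ satisfies this condition on a time interval. By \eqref{Zdot}, each $s_j=(Z_j-Y)\cdot e_j$ increases there at rate at least $V/2$. Hence
$$\int|u_j(Y)|\,\d t\le C\int_\R\frac{\d s}{\max(A_0^2,s^2)}\le C .$$
So the displacement of $Y$ during that interval is bounded by a constant $C_1$.

Let $h_*=1+\max_i|h_i|$. By \eqref{cones} and \eqref{B3},
\begin{equation}\label{distZ}
\alpha r_i-h_*\le\dist(Z_i,\mathcal C)\le r_i+h_*\quad(t\le\tau_i),\qquad\dist(Z_i,\mathcal C)\le h_*\quad(t\ge\tau_i).
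\end{equation}
Consequently, if $\dist(Z_i,\mathcal C)\le\lambda$ at some time, then $\dist(Z_i,\mathcal C)\le(\lambda+h_*)/\alpha+h_*$ at all later times.

Let $Y$ start in $B_M$, and say that it \emph{meets} pair $i$ at the first time when $|Y-Z_i|\le A_0$. There are at most $N$ meetings. At any time, $Y$ is within $C_1$ of its starting point, or within $C_1+A_0$ of a position occupied by some pair at or after its meeting with $Y$. By induction, $\dist(Y,\mathcal C)\le\lambda_k$ until meeting number $k+1$, where
$$\lambda_0=M+C_1,\qquad\lambda_k=(\lambda_{k-1}+A_0+h_*)/\alpha+h_*+C_1+A_0 .$$
Thus $\supp\omega_R$ stays within distance $\lambda_N$ of $\mathcal C$.

\smallskip\noindent\emph{Step 3: the incoming pairs hit their targets.}
Let $t\le\tau_i$. By Step 2 and \eqref{distZ}, $B(Z_i,2a)$ is at distance at least $\alpha r_i-C$ from $\supp\omega_R$. On this disc, therefore,
$$|u_R|\le C(1+r_i)^{-1},\qquad\osc u_R\le C(1+r_i)^{-2}.$$
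We integrate \eqref{Ddot} and then \eqref{Zdot}, using $r_i\le VT$, and obtain
$$|D_i-ae_i^\perp|\le\frac{C}{V(1+r_i)},\qquad|Z_i-\bar Z_i|\le\frac{C\log V}{V}\qquad(t\le\tau_i).$$
Together with the last bound in \eqref{Zdot}, this makes \eqref{B3} strict on $[0,T_n]$. Since $|\dot D_i|\le C$, it also gives, for each fixed $L$,
\begin{equation}\label{aim}
\sup_{t\le T_n,\ r_i\le L}\big(|D_i-ae_i^\perp|+|Z_i-\bar Z_i|\big)\longrightarrow0 .
\end{equation}

\smallskip\noindent\emph{Step 4: convergence of trajectories.}
Pass to a subsequence such that $T_n\to T_\infty$ and $u_R^n\to v$ weakly-$*$ in $L^\infty((0,T)\times\R^2)$. The field $v$ is bounded, divergence free and log-Lipschitz in space. By equicontinuity in space,
\begin{equation}\label{weakint}
\int_s^tu_R^n(r,y^n_r)\,\d r\to\int_s^tv(r,y_r)\,\d r\qquad\text{whenever }y^n\to y\text{ uniformly, with $y$ continuous}.
\end{equation}
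Let $\Psi$ be the flow of $v$ with the shears $S_i$ inserted at the times $\tau_i$. It preserves measure, so almost every $x$ satisfies $\Psi_{\tau_i-}(x)\cdot e_i^\perp\ne h_i$ for all $i$. Fix such an $x$. We claim that
\begin{equation}\label{claim}
Y^n_t(x)\to\Psi_t(x)\qquad\text{if }t\notin\{\tau_1,\dots,\tau_N\}\text{ and }t\le T_n\text{ for all large }n .
\end{equation}

The claim is true at $t=0$. Suppose that it holds at $t'$ and that $[t',t'']$ contains no $\tau_j$. While $Y^n$ stays in a fixed disc, \eqref{B3} and \eqref{far} give $\sum_j|u_j(Y^n)|\le C/V$. So $Y^n$ is bounded and equi-Lipschitz on $[t',t'']$. By \eqref{weakint} and uniqueness for the flow of $v$, the claim propagates to $t''$.

Now let $[t',t'']$ contain exactly one $\tau_i$, in its interior. While $Y^n$ stays in a fixed disc, and for $L_0$ large depending on that disc,
\begin{equation}\label{tail}
|\dot Y^n|\le C+CVr_i^{-2}\qquad\text{if }r_i\ge L_0 .
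\end{equation}
The last term has time integral at most $C/L$ over $\{r_i\ge L\}$. Choosing first the disc and then $L_0$, we see that $Y^n$ is bounded up to time $\tau_i-L_0/V$, and that
\begin{equation}\label{entry}
\lim_{L\to\infty}\limsup_{n\to\infty}\big|Y^n_{\tau_i-L/V}(x)-\Psi_{\tau_i-}(x)\big|=0 .
\end{equation}
Let $q^n(s)$ be the coordinates of $a^{-1}(Y^n_{\tau_i+as/V}(x)-h_ie_i^\perp)$ in the frame $(e_i,e_i^\perp)$. By \eqref{B1}, \eqref{far} and \eqref{aim},
$$\dot q^n(s)=U(q^n(s)-s)+o(1),$$
uniformly when $s$ and $q^n$ are bounded and $q^n$ stays away from $s\pm\ii$. By \eqref{tail} and \eqref{entry}, every limit point of $q^n$ on a half line $(-\infty,s_0]$, with $s_0$ very negative, is the solution $q$ of Lemma \ref{lem-drift} issued from the coordinates of $\Psi_{\tau_i-}(x)$. This solution stays away from the vortices, so Gronwall's lemma gives $q^n\to q$ on every compact interval. Hence
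$$\lim_{L\to\infty}\limsup_{n\to\infty}\big|Y^n_{\tau_i+L/V}(x)-S_i(\Psi_{\tau_i-}(x))\big|=0 .$$
By \eqref{tail} again, $Y^n$ is bounded on $[\tau_i+L/V,t'']$ for large $L$. Each of its limit points on $(\tau_i,t'']$ is an integral curve of $v$ that tends to $\Psi_{\tau_i}(x)$ as $t\downarrow\tau_i$. This proves \eqref{claim}.

\smallskip\noindent\emph{Step 5: conclusion.}
Let $t<T_\infty$ with $t\notin\{\tau_1,\dots,\tau_N\}$. By \eqref{claim} the measures $|\omega^n_{R,t}|\,\d x$ are tight, while $|Z_i(t)|\to\infty$. Hence \eqref{BS} gives $\sup_{B(Z_i(t),2a)}|u^n_{R,t}|\to0$. By \eqref{Ddot} and dominated convergence,
$$\sup_{t\le T_n}|D_i-ae_i^\perp|\to0 .$$
All three bounds \eqref{B1}--\eqref{B3} have now been improved, so $T_n=T$ for large $n$.

For $\phi\in C_c^\infty$, \eqref{claim} gives $\int\omega_0^n\,\phi(Y^n_t)\,\d x\to\int\omega_0\,\phi(\Psi_t)\,\d x$. Thus $\omega^n_{R,t}\rightharpoonup\omega_0\circ\Psi_t^{-1}$, and $v_t=K*(\omega_0\circ\Psi_t^{-1})$ for almost every $t$. By Yudovich's uniqueness theorem between the kicks, $\omega_0\circ\Psi_t^{-1}=w_t$ and $\Psi=\Phi$. The limit does not depend on the subsequence, which proves (i). Assertion (ii) follows from (i), \eqref{B3} and \eqref{far}.
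\end{proof}

\section{Proof of Theorem \ref{thm-LLN}}

From now on $w$ is the kicked solution for the Poisson marks $\Pi$, and $v=K*w$. Almost surely there are finitely many marks and they satisfy the assumptions of Proposition \ref{prop-kick}. Unlike the Euler solution, $w$ is adapted to the filtration generated by the marks with $\tau\le t$. Constants no longer depend on $a$ or on the marks. In particular, $\|v\|_{L^\infty}+\|\bar u\|_{L^\infty}\le C$.

Let $\Lambda=\beta a^{-3}\d e\,\d h$ on $S^1\times[-1/a,1/a]$, and put
$$J_{e,h}(f,\phi)=\<f,\phi\circ S_{e,h}-\phi\>,\qquad L_a\phi=\int(\phi\circ S_{e,h}-\phi)\,\d\Lambda .$$
Let $f_t=f_0\circ\Phi_t^{-1}$ with $f_0\in\K_M$; the main example is $f=w$. If $\phi_s(x)$ is smooth and bounded with bounded derivatives, then compensating the jumps gives
\begin{equation}\label{Ito}
\<f_t,\phi_t\>=\<f_0,\phi_0\>+\int_0^t\<f_s,\partial_s\phi_s+v_s\cdot\nabla\phi_s+L_a\phi_s\>\,\d s+\mathcal M_t .
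\end{equation}
Here $\mathcal M$ is the integral of $J_{e,h}(f_{s-},\phi_s)$ against the compensated Poisson measure. It is a martingale with bracket $\int_0^t\int|J_{e,h}(f_s,\phi_s)|^2\,\d\Lambda\,\d s$.

\begin{lemma}\label{lem-gen}
Let $I_t=\int(1+|x|^2)|f_t|\,\d x$. For $t\le T$ we have $\E I_t\le C$ and
\begin{equation}\label{generr}
\big\|\<f_t,L_a\phi-\nu\Delta\phi\>\big\|_{L^2(\P)}\le Ca\big(\|\nabla^2\phi\|_{L^\infty}+\|\nabla^3\phi\|_{L^\infty}\big).
\end{equation}
\end{lemma}

\begin{proof}
The substitution $h=x\cdot e^\perp-ab$ gives
$$L_a\phi(x)=\beta a^{-2}\iint_{|x\cdot e^\perp-ab|\le1/a}\big[\phi(x+a\xi(b)e)-\phi(x)\big]\,\d b\,\d e .$$
The domain is invariant under $(e,b)\mapsto(-e,-b)$ and $\xi$ is even, so the linear term in Taylor's formula vanishes. In particular $|L_a\phi|\le C\|\nabla^2\phi\|_{L^\infty}$.

The quadratic term, integrated over all $b\in\R$, equals $\frac{\beta m_2}{2}\int(e\cdot\nabla)^2\phi\,\d e=\nu\Delta\phi$. If $|x|\le1/(2a)$, the omitted values of $b$ satisfy $|b|\ge1/(2a^2)$. The cubic remainder is at most $\beta m_3a\|\nabla^3\phi\|_{L^\infty}$. By the decay of $\xi$,
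\begin{equation}\label{taylor}
|L_a\phi-\nu\Delta\phi|(x)\le Ca\|\nabla^3\phi\|_{L^\infty}+C\big(a+\mathbf 1_{\{|x|>1/(2a)\}}\big)\|\nabla^2\phi\|_{L^\infty}.
\end{equation}

Apply \eqref{Ito} to $|f|$ and $\phi=(1+|x|^2)/(1+\eta(1+|x|^2))$, which satisfies $|\nabla\phi|\le2\phi$ and $|\nabla^2\phi|\le C$ uniformly in $\eta\in(0,1)$. Gronwall's lemma and the limit $\eta\to0$ give $\E I_t\le C$. The mass of $|f_t|$ outside $B_{1/(2a)}$ is at most $C\wedge4a^2I_t$, so its second moment is at most $Ca^2$. Now \eqref{generr} follows from \eqref{taylor}.
\end{proof}

\begin{proposition}\label{prop-rate}
For all $\omega_0\in\K_M$, $a\in(0,1)$ and $t\le T$, we have $\E\|v_t-\bar u_t\|_{L^2(\R^2)}^2\le Ca$.
\end{proposition}

\begin{proof}
Put $\delta=w-\bar\omega$ and $\hat f(k)=\int f{\rm e}^{-\ii k\cdot x}\d x$. Then
$$g(t)^2:=\E\|v_t-\bar u_t\|_{L^2}^2=(2\pi)^{-2}\,\E\int|k|^{-2}|\hat\delta_t(k)|^2\,\d k .$$
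Since $\delta$ has zero integral, $|\hat\delta(k)|\le|k|\int|x||\delta|\,\d x$. Thus $g$ is bounded by Lemma \ref{lem-gen}. Because $\|\delta\|_{L^2}\le C$, the frequencies $|k|>a^{-1/2}$ contribute at most $Ca$ to $g^2$.

For the other frequencies, take $\phi_s={\rm e}^{-\nu|k|^2(t-s)}{\rm e}^{-\ii k\cdot x}$ in \eqref{Ito} and subtract the corresponding identity for $\bar\omega$. This gives $\hat\delta_t(k)=\mathcal N(k)+\mathcal R(k)+\mathcal M(k)$, where $\mathcal M(k)$ is the martingale term and
$$\mathcal N(k)=\int_0^t\<w_sv_s-\bar\omega_s\bar u_s,\nabla\phi_s\>\,\d s,\qquad\mathcal R(k)=\int_0^t\<w_s,L_a\phi_s-\nu\Delta\phi_s\>\,\d s .$$

We have ${\rm div}(wv)={\rm curl\,div}(v\otimes v)$, the same identity for $\bar u$, and $\|v\otimes v-\bar u\otimes\bar u\|_{L^2}\le C\|v-\bar u\|_{L^2}$. Therefore
$$\big\||k|^{-1}\mathcal N\big\|_{L^2(\d k)}\le C\int_0^t(t-s)^{-1/2}\|v_s-\bar u_s\|_{L^2}\,\d s .$$
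Next, \eqref{generr} gives $\|\mathcal R(k)\|_{L^2(\P)}\le Ca(|k|^2+|k|^3)(1\wedge|k|^{-2})\le Ca|k|$, so that
$$\E\int_{|k|\le a^{-1/2}}|k|^{-2}|\mathcal R|^2\,\d k\le Ca .$$

For the martingale, use coordinates $x=\sigma e+ye^\perp$ and write $J_{e,h}(w,\phi)=\<F,\nabla\phi\>$ with
$$F(\sigma,y)=e\int_0^{a\xi((y-h)/a)}w(\sigma-\sigma',y)\,\d\sigma'.$$
Then $\|F(\cdot,y)\|_{L^2(\R)}\le a\xi((y-h)/a)\|w(\cdot,y)\|_{L^2(\R)}$. We use Plancherel's identity in $\sigma$, Minkowski's inequality in $y$, and integrate the Gaussian factor in $k\cdot e^\perp$. This yields
$$\int|k|^{-2}|J_{e,h}(w_s,\phi_s)|^2\,\d k\le\frac{C}{\sqrt{t-s}}\Big(\int a\xi\Big(\frac{y-h}a\Big)\|w_s(\cdot,y)\|_{L^2(\R)}\,\d y\Big)^2 .$$
By Young's inequality, the integral in $h$ of the last square is at most $a^4m_1^2\|w_s\|_{L^2}^2$. The It\^o isometry gives $\E\int|k|^{-2}|\mathcal M|^2\,\d k\le Ca^{-3}a^4=Ca$.

Altogether,
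$$g(t)\le C\sqrt a+C\int_0^t(t-s)^{-1/2}g(s)\,\d s ,$$
and the singular Gronwall lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-LLN}]
Fix $a$ and $t$. Choose $V_n\to\infty$ and $\omega_0^n\in\K_M$ along which the upper limit is attained. We may assume that $\omega_0^n\rightharpoonup\omega_0$. Let $w^n$ and $\bar u^n$ be the kicked solution and the Navier--Stokes velocity with datum $\omega_0^n$.

Almost surely $t$ is not a kick time. By Proposition \ref{prop-kick} and the weak continuity of the kicked solution, both $u_t^n$ and $K*w_t^n$ then converge to $K*w_t$ uniformly on $B_{1/a}$. Dominated convergence and Proposition \ref{prop-rate} give
$$\limsup_{n\to\infty}\E\Big[1\wedge\|u_t^n-\bar u_t^n\|_{L^2(B_{1/a})}^2\Big]\le2\sup_n\E\|K*w_t^n-\bar u_t^n\|_{L^2}^2\le Ca .\qedhere$$
\end{proof}

\section{Proofs of Theorem \ref{thm-CLT} and Corollary \ref{cor-scalar}}

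Let $\omega_0\in C_c^\infty$. Given $t$ and $\phi\in C_c^\infty$, consider the backward equation
\begin{equation}\label{adjoint}
\partial_s\phi_s+\nu\Delta\phi_s+\bar u_s\cdot\nabla\phi_s-\sum_{i=1}^2K_i*(\bar\omega_s\partial_i\phi_s)=0,\qquad\phi_t=\phi .
\end{equation}
The last two terms are bounded from $C_b^{m+1}$ to $C_b^m$ for every $m$. Hence Picard iteration in the mild formulation gives a unique solution with all derivatives bounded. We define the solution of \eqref{fluct} by duality:
\begin{equation}\label{zeta}
\<\zeta_t,\phi\>=\int_0^t\<\bar\omega_s\nabla\phi_s,\d W_s\>.
\end{equation}
This is a centred Gaussian variable with variance $\int_0^t\iint(\bar\omega_s\nabla\phi_s)(x)\cdot Q(x-y)(\bar\omega_s\nabla\phi_s)(y)\,\d x\,\d y\,\d s$.

For a vector field $F\in L^1\cap L^\infty$, put $\mathcal XF(e,h)=\int_\R e\cdot F(\sigma e+he^\perp)\,\d\sigma$. Polar coordinates, first in space and then in frequency, give
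\begin{equation}\label{Xray}
\|\mathcal XF\|_{L^2(\d e\,\d h)}^2=\frac1\pi\iint F(x)\cdot\frac{(x-y)\otimes(x-y)}{|x-y|^3}F(y)\,\d x\,\d y\le C\int\frac{|\hat F(k)|^2}{|k|}\,\d k .
\end{equation}
Likewise, $Pf(e,h)=\int_\R|f|(\sigma e+he^\perp)\,\d\sigma$ satisfies
\begin{equation}\label{Pf}
\|Pf\|^2_{L^2(\d e\,\d h)}=\frac1\pi\iint\frac{|f(x)||f(y)|}{|x-y|}\,\d x\,\d y\le C\|f\|_{L^1\cap L^\infty}^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-CLT}]
By Proposition \ref{prop-kick}, $\<\omega_{t_j},\phi^j\>\to\<w_{t_j},\phi^j\>$ almost surely as $V\to\infty$. It remains to study $\delta=w-\bar\omega$ as $a\to0$. Insert the solution of \eqref{adjoint} in \eqref{Ito} and subtract the identity for $\bar\omega$. Since $K$ is odd, the terms linear in $\delta$ cancel:
$$\<\delta_t,\phi\>=\mathcal M_t+\int_0^t\<w_s,L_a\phi_s-\nu\Delta\phi_s\>\,\d s+\int_0^t\<\delta_s,(K*\delta_s)\cdot\nabla\phi_s\>\,\d s .$$
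After integration by parts, the last integrand is at most $C\|\nabla^2\phi_s\|_{L^\infty}\|K*\delta_s\|_{L^2}^2$. By \eqref{generr} and Proposition \ref{prop-rate}, both integrals are $O(a)$ in $L^1(\P)$.

By the Cram\'er--Wold device, it suffices to treat $a^{-1/2}\mathcal M_T$, where now $\phi_s=\sum_jc_j\phi_s^j\mathbf 1_{\{s\le t_j\}}$ and $\phi^j_s$ solves \eqref{adjoint} with final datum $\phi^j$ at time $t_j$. We check the two hypotheses of the martingale central limit theorem \cite[Section VIII.3]{JS}. They are the convergence in probability of the bracket to a continuous deterministic function, and the Lindeberg condition.

Write $J=J_{e,h}(w_s,\phi_s)$ and $\chi_a=a^{-1}\chi(\cdot/a)$ for $\chi\in\{\xi,\xi^2\}$. With convolutions taken in $h$, Taylor's formula gives
\begin{equation}\label{jump}
a^{-2}|J|\le C\,\xi_a*Pw_s,\qquad\big|a^{-2}J-\xi_a*\mathcal X(w_s\nabla\phi_s)\big|\le Ca\,(\xi^2)_a*Pw_s .
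\end{equation}
By \eqref{Pf}, the density of the bracket is bounded:
\begin{equation}\label{density}
a^{-1}\int J^2\,\d\Lambda=\beta\,\big\|a^{-2}J\,\mathbf 1_{\{|h|\le1/a\}}\big\|_{L^2(\d e\,\d h)}^2\le C .
\end{equation}

To find its limit, let $F=\delta_s\nabla\phi_s$. This field is bounded in $L^1\cap L^2$, and $\E\|F\|_{H^{-1}}^2\le Ca$ by Proposition \ref{prop-rate}. Splitting the last integral in \eqref{Xray} at $|k|=\sqrt a$ and $|k|=1/\sqrt a$, we get
$$\E\|\mathcal XF\|_{L^2(\d e\,\d h)}^2\le C\sqrt a+Ca^{-1/2}\,\E\|F\|_{H^{-1}}^2\le C\sqrt a .$$
Also $\xi_a*\mathcal X(\bar\omega_s\nabla\phi_s)\to m_1\mathcal X(\bar\omega_s\nabla\phi_s)$ in $L^2(\d e\,\d h)$. By \eqref{jump}, the quantity \eqref{density} therefore converges in probability to $\beta m_1^2\|\mathcal X(\bar\omega_s\nabla\phi_s)\|_{L^2}^2$. By dominated convergence, \eqref{Xray} and \eqref{Q}, the bracket of $a^{-1/2}\mathcal M$ converges to that of $\int\<\bar\omega_s\nabla\phi_s,\d W_s\>$.

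Finally, the Cauchy--Schwarz inequality gives
$$J^2\le Ca^2\int(1+|x|^2)w_s^2\,\d x\int\frac{\xi((x\cdot e^\perp-h)/a)^2}{1+|x|^2}\,\d x\le Ca^3I_s .$$
With \eqref{density} and Lemma \ref{lem-gen}, this yields $a^{-2}\,\E\int_0^T\!\int J^4\,\d\Lambda\,\d s\le Ca^2$, which implies the Lindeberg condition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-scalar}]
Let $f_t=\theta_0\circ\Phi_t^{-1}$. By Proposition \ref{prop-kick}(i), $\<\theta_t,\phi\>\to\<f_t,\phi\>$ almost surely and boundedly as $V\to\infty$. Let $\phi_s$ solve \eqref{adjoint} without its nonlocal term. Then \eqref{Ito} gives
$$\<f_t-\bar\theta_t,\phi\>=\mathcal M_t+\int_0^t\<f_s,L_a\phi_s-\nu\Delta\phi_s\>\,\d s+\int_0^t\<f_s,(v_s-\bar u_s)\cdot\nabla\phi_s\>\,\d s .$$
The three terms are $O(\sqrt a)$ in $L^2(\P)$. This follows respectively from \eqref{density} with $f$ in place of $w$, from \eqref{generr}, and from Proposition \ref{prop-rate}.
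\end{proof}

\section{Appendix: Confinement of a vortex core}

The next lemma is of the type proved by Marchioro and Pulvirenti \cite{MP} for Lipschitz external fields. We include a proof for log-Lipschitz fields, using high moments as in \cite{ISG}.

\begin{lemma}\label{lem-core}
For $A\ge1$ and $R>0$ there is $\eps_0(A,R)>0$ with the following property. Let $\eps\le\eps_0$, $|\Gamma|\le A$ and $T'\le A$. Let $\rho_0=\varrho_\eps(\cdot-x_0)$ be transported on $[0,T']$ by a measure preserving flow with bounded velocity $\Gamma K*\rho_t+F_t$, where
$$|F_t(x)-F_t(y)|\le A\,\ell(|x-y|)\qquad\text{for }x,y\in\supp\rho_t .$$
Then $\supp\rho_t\subset B(X_t,R)$ for $t\le T'$, where $X_t=\int x\rho_t\,\d x$.
\end{lemma}

\begin{proof}
Constants depend only on $A$ and $\varrho$. We use the following form of Osgood's lemma. If $f_0>0$ is small, $f(0)\le f_0$, and $\dot f\le C\ell(f)$ whenever $f\ge f_0$, then
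\begin{equation}\label{osgood}
f(t)\le{\rm e}^2f_0^{\exp(-CA)}\qquad(t\le A).
\end{equation}

Measure positions from $X_t$, and put $\mu_p=(\int|x|^p\rho\,\d x)^{1/p}$. We have $\dot X=\int F\rho\,\d x$. By concavity of $\ell$, for $x\in\supp\rho$ and $p\geq2$,
\begin{equation}\label{ext}
|F(x)-\dot X|\le A\,\ell(|x|+\mu_1)\le A\,\ell(\mu_p)\big(2+|x|/\mu_p\big).
\end{equation}
The self-induced field is handled by symmetrization:
$$\iint|x|^{p-2}x\cdot K(x-y)\rho(x)\rho(y)\,\d x\,\d y=-\frac1{4\pi}\iint\big(|x|^{p-2}-|y|^{p-2}\big)\frac{x\cdot y^\perp}{|x-y|^2}\rho(x)\rho(y)\,\d x\,\d y .$$
This vanishes for $p=2$. For $p\ge4$ it is at most $Cp\,\mu_2\mu_p^{p-3}$ in absolute value, because $|x\cdot y^\perp|\le(|x|\wedge|y|)|x-y|$. Consequently,
$$\dot\mu_2\le3A\,\ell(\mu_2),\qquad\dot\mu_p\le Cp\,\mu_2\mu_p^{-2}+3A\,\ell(\mu_p)\quad(p\ge4).$$

By \eqref{osgood}, $\mu_2\le\eps^\gamma$ for some $\gamma\in(0,1)$ and all small $\eps$. Thus $\dot\mu_p\le C\ell(\mu_p)$ whenever $\mu_p\ge(p\eps^\gamma)^{1/3}$, with $C$ independent of $p$. By \eqref{osgood} again, there is $\lambda\in(0,1)$, independent of $p$, such that $\mu_p\le\eps^{2\lambda}$ once $\eps$ is small depending on $p$.

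Fix $p=4/\lambda$. The mass of $\rho$ outside $B(X,\eps^\lambda)$ is at most $\eps^4$. Since $\rho\le C\eps^{-2}$, this mass generates a velocity at most $C\eps$, by \eqref{BS}. Consider a trajectory in $\supp\rho$ at distance $r\ge\eps^{\lambda/3}$ from $X$. The identity $x\cdot K(x-y)=-x\cdot y^\perp/(2\pi|x-y|^2)$ shows that the mass inside $B(X,\eps^\lambda)$ gives it a radial velocity at most $C\eps^\lambda r^{-2}$. With \eqref{ext},
$$\dot r\le C\eps^\lambda r^{-2}+C\eps+A\,\ell(2r)\le C\ell(r).$$
A last application of \eqref{osgood} bounds the radius of the support by a constant times a positive power of $\eps$.
\end{proof}

\end{document}
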